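\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}
\newcommand{\T}{\mathbb T}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sF}{\mathscr F}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
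\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\ad}{\operatorname{ad}^0}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\cchar}{char}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Anticyclotomic main conjectures]{Anticyclotomic main conjectures for Heegner cycles and Hida families at split, inert and ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k\geq4$ and trivial character, with good ordinary reduction and large residual image at a prime $p\geq5$. Let $K$ be an imaginary quadratic field satisfying a generalized Heegner hypothesis. We prove the integral main conjecture for the Heegner cycles of $f$ over the anticyclotomic $\Z_p$-extension of $K$, and its definite counterpart. The prime $p$ may be split, inert or ramified in $K$, anomalous, and small compared with $k$. Nothing is assumed on the ramification of the residual representation. Under the same conditions and the classical Heegner hypothesis, we prove Howard's two-variable main conjecture for big Heegner points.
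\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Iwasawa main conjectures (IMC) for a $p$-ordinary modular form over the anticyclotomic $\Z_p$-extension of an imaginary quadratic field. In weight two, many cases are known by work of Burungale--Castella--Kim \cite{BCK}, Sweeting \cite{Sw}, Bertolini--Longo--Venerucci \cite{BLV} and Burungale--Castella--Skinner \cite{BCS}, among others. In higher weight, one divisibility was proved by Chida--Hsieh \cite{ChH2} in the definite setting and by Longo--Vigni \cite{LV} in the indefinite one. Longo--Pati--Vigni \cite{LPV} recently obtained equality under a list of arithmetic hypotheses. We show that ordinarity and a condition on the residual image are enough, and we extend the result to Hida families.

Let $f\in S_k(\Gamma_0(N))$ be a newform of weight $k=2r+2\geq4$, and let $K$ be an imaginary quadratic field of discriminant $-D_K$. Suppose that $N=MD$, where the prime factors of $M$ split in $K$ and $D$ is a square-free product of inert primes. The setting is \emph{definite} or \emph{indefinite} according as $D$ has an odd or an even number of prime factors. Let $\cO$ be the ring of integers of a finite extension $F$ of $\Q_p$ containing the coefficients of $f$. Let $T$ be a stable $\cO$-lattice in the self-dual twist $V$ of the Galois representation of $f$, with reduction $\bar\rho$. When $f$ is ordinary, write $0\to T^+\to T\to T^-\to0$ for the filtration at $p$.

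Let $K_\infty=\bigcup K_n$ be the anticyclotomic $\Z_p$-extension, $\Gamma$ its Galois group, $\Lambda=\cO[\![\Gamma]\!]$, and $\iota$ the usual involution of $\Lambda$. Let $\mathcal S(T)\subset\varprojlim H^1(K_n,T)$ consist of the classes that are unramified outside $Np$ and come from $T^+$ above $p$. Let $\mathcal X(T)$ be the Pontryagin dual of the group of classes in $H^1(K_\infty,V/T)$ that are locally trivial away from $p$ and come from $T^+\otimes F/\cO$ above $p$. Regularized Gross points give a theta element $\theta_\infty\in\Lambda$ in the definite setting, and regularized Heegner cycles give a class $\kappa_\infty\in\mathcal S(T)$ in the indefinite setting (\S\ref{special}).

\begin{itheorem}[Definite IMC]\label{A}
In the definite setting, under Assumption \ref{ass}, the $\Lambda$-module $\mathcal X(T)$ is torsion, its $\mu$-invariant is zero, and $\cchar_\Lambda\mathcal X(T)=(\theta_\infty\theta_\infty^\iota)$.
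\end{itheorem}

Earlier cases in higher weight are in \cite{CKL} and \cite[Theorem A]{LPV}. Our main concern is the indefinite setting.

\begin{itheorem}[Indefinite IMC]\label{B}
In the indefinite setting, under Assumption \ref{ass}, the class $\kappa_\infty$ is not torsion, $\mathcal S(T)$ and $\mathcal X(T)$ have rank one over $\Lambda$, and
\[
\cchar_\Lambda\bigl(\mathcal X(T)_\tors\bigr)=\cchar_\Lambda\bigl(\mathcal S(T)/\Lambda\kappa_\infty\bigr)^2 .
\]
Both sides have $\mu$-invariant zero.
\end{itheorem}

Theorem B of \cite{LPV} requires $p\nmid D_K$ and takes the non-triviality of $\kappa_\infty$ as a hypothesis, which is supplied by \cite{Bu} when $p$ splits (see also \cite{CH}).

Now let $D=1$. Let $\I$ be the normalization of the branch of the Hida family through $f$, let $\T$ be the self-dual twist of its Galois representation that specializes to $T$, and let $\mathfrak z_\infty\in\mathcal S(\T)$ be Howard's big Heegner class over $K_\infty$ \cite{Ho2}. The modules $\mathcal S(\T)$ and $\mathcal X(\T)$ are defined as above.

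\begin{itheorem}[IMC for big Heegner points]\label{C}
Suppose that $D=1$ and that Assumption \ref{ass} holds. Then $\mathcal S(\T)$ and $\mathcal X(\T)$ have rank one over $R=\I[\![\Gamma]\!]$, and
\[
\cchar_R\bigl(\mathcal X(\T)_\tors\bigr)=\cchar_R\bigl(\mathcal S(\T)/R\,\mathfrak z_\infty\bigr)^2
\]
as divisorial ideals of $R$.
\end{itheorem}

This is \cite[Conjecture 3.3.1]{Ho2}. One divisibility was obtained under further hypotheses by Fouquet \cite{Fo} (see also \cite{Ze}). Castella--Wan \cite{CW} proved an equality of this kind for split $p$ and square-free level, under ramification hypotheses on $\bar\rho$.

The three theorems hold under the following conditions, which are in force throughout.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $p\geq5$, $p\nmid N$ and $a_p(f)\in\cO^\times$.
\item The image of $\bar\rho$ contains a conjugate of $\SL_2(\F_0)$, where $\F_0$ is the field generated by the traces of $\bar\rho$.
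\end{enumerate}
\end{assumption}

Condition (2) follows from the big image hypothesis of \cite{LPV}. That paper also assumes that $N$ is square-free, that $p>k+1$ and $\#(\F_p^\times)^{k-1}>5$, that $p$ is non-anomalous and divides neither $D_K$ nor the index of the Hecke order, and that $\bar\rho$ is ramified at certain primes dividing $N$. None of this is needed here, and $p$ may divide the class number of $K$. We do not treat $p\leq3$ or small residual image.

We use the congruence method of Bertolini--Darmon \cite{BD} and Howard \cite{Ho1}. As in \cite{ChH2}, we carry it out in weight two, with deep level at $p$. The usual way to reach equality, following W.~Zhang \cite{Zh}, is to find a level-raised theta element that is a unit. In our generality local factors can prevent this. We show instead that the two sides of the conjecture differ by an element $\delta$ of the Iwasawa algebra which is unchanged by level raising. We then evaluate $\delta$ at one point, using a newform $g$ of weight $k$ that is highly congruent to $f$ and has finite Selmer group over $K$. The use of such a form, and of ultraproducts of primes, is due in weight two to Sweeting \cite{Sw}. Our construction of $g$ follows ideas of Ramakrishna \cite{Ra} and Khare \cite{Kh}, and the comparison of its periods follows Ribet--Takahashi \cite{RT}. We need no mod $p$ multiplicity one theorem for division algebras.

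The lower bound for Selmer groups comes from the cyclotomic main conjecture over $\Q$, in the form proved in recent preprints of Xu \cite{Xu1,Xu2} (Theorem \ref{xu}). It is applied to $g$ and to its twist by $K$ separately, so the decomposition of $p$ in $K$ is immaterial. The assertions on ranks and the upper bounds do not depend on it.

\subsection*{Notation and conventions}
We write $\varpi$, $\F$ and $\ord$ for a uniformizer, the residue field and the normalized valuation of $\cO$. We fix $\mathbb C\simeq\overline\Q_p$, and $\doteq$ denotes equality up to a $p$-adic unit. Frobenius elements and reciprocity maps are arithmetic. The cyclotomic character is $\chi$, the Teichm\"uller character is $\omega$, and $\chi_K$ is the character of $K$. Thus $\det T=\chi$, and $\Frob_q$ has trace $q^{-r}a_q(f)$. A hat denotes tensor product with $\widehat\Z$.

A newform $g$ is \emph{eligible} if it is ordinary, of weight $k$, trivial character and level $N_g$ prime to $p$, with coefficients in $\cO$, and if its self-dual lattice $T_g$ reduces to $\bar\rho$. The unit root of its Hecke polynomial at $p$ is $\alpha=\alpha_g$.

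\section{Preliminaries on quaternion algebras}

\subsection{Shimura curves and Shimura sets}
Let $d$ be square-free and prime to $p$, and let $B/\Q$ be the quaternion algebra of discriminant $d$. We call $d$ definite or indefinite as $B$ is. For a compact open subgroup $\cK\subset\widehat B^\times$ containing $\widehat\Z^\times$, let $X_\cK$ be the finite set $B^\times\backslash\widehat B^\times/\cK$ if $d$ is definite, and the Shimura curve over $\Q$ of level $\cK$ otherwise.

Away from $p$ we use an Eichler order, of level $M$ unless stated otherwise. We write $X$, $X_\Iw$ and $X_s$ when the level at $p$ is, respectively, $\GL_2(\Z_p)$, the upper Iwahori subgroup, and the group $\cK_s$ of matrices that are upper triangular with equal diagonal entries modulo $p^s$. Adding Iwahori level at a prime $q$ gives $X_\cK(q)$, with degeneracy maps $\pi_1,\pi_2$ to $X_\cK$.

Let $\sF$ be a finitely generated $\cO$-module with a continuous action of the $p$-component of $\cK/\widehat\Z^\times$. An $\sF$-valued divisor is a sum of symbols $[b,P]$, where $b$ is a point at infinite level and $P\in\sF$. These are linear in $P$ and satisfy $[bu,P]=[b,u_pP]$ for $u\in\cK$. Hecke operators act covariantly, by right translation. Let $\fm$ be the maximal ideal attached to $\bar\rho$ in the algebra of good Hecke operators $T_q$; omitting finitely many $q$ is harmless. Let $\cH(X_\cK,\sF)$ be the localization at $\fm$ of the module of divisors if $d$ is definite, and of $H^1_{\text{\'et}}(X_{\cK,\overline\Q},\sF(1))$ if $d$ is indefinite.

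Since $p\geq5$, stabilizers of points have order prime to $p$. When they must be trivial, we tacitly add level $\Z_{q_0}^\times(1+q_0\mathrm M_2(\Z_{q_0}))$ at a large prime $q_0\not\equiv\pm1\pmod p$ and take invariants under $\mathrm{PGL}_2(\F_{q_0})$, a group of order prime to $p$. As $\fm$ is not Eisenstein, the cusps and the groups $H^0$, $H^2$ of the curves contribute nothing after localization. Hence $\cH(X_\cK,-)$ is exact, and on a curve every divisor rational over a field $E$ has an Abel--Jacobi class in $H^1(E,\cH(X_\cK,\sF))$.

\begin{theorem}[Ihara's lemma]\label{ihara}
Suppose that $\cK$ is maximal at $q\nmid dp$, and that either $d$ is definite or $\sF=\F$. Then $\pi_1^*+\pi_2^*:\cH(X_\cK,\sF)^2\to\cH(X_\cK(q),\sF)$ is injective.
\end{theorem}

\begin{proof}
For definite $d$, an element of the kernel gives a function invariant under $\SL_2(\Q_q)$. By strong approximation it factors through the reduced norm, so it is Eisenstein. For $d=1$ see \cite[\S4]{Ri1}. The remaining case is \cite[Theorem 1.1]{MS}, which allows any level at $p$ when the image of $\bar\rho$ contains $\SL_2(\F_p)$.
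\end{proof}

\subsection{Special points and reduction}\label{reduction}
Suppose that the primes dividing $d$ are inert in $K$ and that those dividing the Eichler level split. We embed $K$ in $B$ so that $\cO_K$ lies in the Eichler order, and so that $\sqrt{-D_K}=\smat01{-D_K}0$ at $p$. For $b\in\widehat B^\times$, let $[b]$ be the corresponding point of the Shimura set, or the CM point of the curve given by $b$ and a fixed point of $K^\times$. We choose that fixed point so that $a\in\widehat K^\times$ acts through the reciprocity map by $[b]\mapsto[ab]$.

We recall the standard description of reduction at a prime $\ell\nmid dp$ where $\cK$ is maximal \cite{BC,Buz,Ri2}; for (R3) see \cite[\S\S5, 8, 9]{BD} and \cite[\S3]{CV}. It is compatible with all correspondences away from $\ell$. Only (R3) involves $K$.

\begin{itemize}
\item[(R1)] If $d$ is indefinite, $X_\cK$ has good reduction $Y$. The supersingular points are rational over $\F_{\ell^2}$ and form the Shimura set of discriminant $d\ell$. The reduction of $X_\cK(\ell)$ consists of two copies of $Y$ crossing at these points, and $\pi_1=(1,\varphi)$, $\pi_2=(\varphi,1)$, where $\varphi$ is the Frobenius morphism.
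\item[(R2)] If $d$ is definite, the curve of discriminant $d\ell$ is a Mumford curve over $\Q_{\ell^2}$. Its dual graph has vertices $X_\cK\sqcup X_\cK$ and edges $X_\cK(\ell)$.
\item[(R3)] Let $\ell$ be inert in $K$. The adeles away from $\ell$ of the algebras of discriminants $d$ and $d\ell$ can be identified, compatibly with the embeddings of $K$, so that the following holds. A CM point $[b]$ with $b_\ell=1$ reduces to the supersingular point $[b]$ in (R1), and to a smooth point of the component $[b]$ in the first copy of $X_\cK$ in (R2).
\end{itemize}

\subsection{Polynomial representations}
Let $\sL$ be the module of homogeneous polynomials of degree $2r$ over $\cO$ in $v=(x,y)$, with $(uP)(v)=\det(u)^{-r}P(vu)$. Put $t=\smat p001$. The operators $T_p$ on $X$ and $U_p$ on $X_\Iw$ send $[b,P]$ to $\sum_{h\in\cK t\cK/\cK}[bh,p^rh^{-1}P]$. Note that
\begin{equation}\label{contract}
p^{rs}\smat{p^s}i01^{-1}P=P(x,p^sy-ix)\equiv P(1,-i)\,x^{2r}\pmod{p^s}.
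\end{equation}
On $\cH(X_s,\cO)$ we have the usual $U_p$, and operators $\langle a\rangle$ given by $\smat a001$ for $a\in\Z_p^\times$. The rule $[b]\mapsto[b,x^{2r}]$ defines a map
\[
m_s:\cH(X_s,\cO)\longrightarrow\cH(X_\Iw,\sL/p^s)
\]
which commutes with $U_p$ and satisfies $m_s\langle a\rangle=a^rm_s$.

Let $g$ be eligible, with $N_g=M'd$ and $(M',d)=1$, and use Eichler level $M'$. By Jacquet--Langlands there is a Hecke-equivariant surjection $\phi_g$ from $\cH(X,\sL)$ onto $\cO$ if $d$ is definite, and a Hecke- and Galois-equivariant one onto $T_g$ if $d$ is indefinite. It is unique up to a unit. On $X_\Iw$ put
\[
\pi_1[b,P]=[b,P],\qquad\pi_2[b,P]=\bigl[b\smat100p,P(px,y)\bigr],\qquad\phi_g^\sharp=\phi_g\circ(\pi_1-\alpha^{-1}\pi_2).
\]
From $\pi_1U_p=T_p\pi_1-\pi_2$ and $\pi_2U_p=p^{k-1}\pi_1$ we get $\phi_g^\sharp U_p=\alpha\phi_g^\sharp$. Finally, normalize the invariant pairing on $\sL\otimes F$ by $\langle x^{2r},y^{2r}\rangle=1$. The next lemma is a form of Hida's control theorem.

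\begin{lemma}\label{control}
\begin{enumerate}
\item The map $\phi_g^\sharp m_s$ is surjective modulo $\varpi$.
\item The induced pairing is perfect on the $T_p$-ordinary part of $\cH(X,\sL)$.
\item Let $d$ be definite and $m\leq s$. Let $\psi:\cH(X_s,\cO)\to\cO/\varpi^m$ satisfy $\psi U_p=\alpha\psi$ and $\psi\langle a\rangle=a^r\psi$. Then $\psi=\tilde\psi m_s$ for a functional $\tilde\psi$ on $\cH(X_\Iw,\sL)$ with $\tilde\psi U_p=\alpha\tilde\psi$. The construction of $\tilde\psi$ commutes with correspondences away from $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{contract}, the operator $T_p$ on $\cH(X,\sL/\varpi)$ factors through the map $\cH(X_\Iw,\F x^{2r})\to\cH(X,\sL/\varpi)$ induced by $\pi_1$. The source of this map is a quotient of $\cH(X_s,\cO)$, by exactness. Since $a_p(g)$ is a unit and $\pi_2m_s$ is divisible by $p^{2r}$, we get (1).

The dual lattice $\sL'$ is spanned by the $\binom{2r}ix^iy^{2r-i}$, so $x^{2r}\in\sL'\subset\sL$. The same factorization and Nakayama's lemma show that $\cH(X,\sL')\subset\cH(X,\sL)$ is an equality on ordinary parts. This gives (2).

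For (3), formula \eqref{contract} shows that $n_s[b,P]=\sum_{i\bmod p^s}P(1,-i)\bigl[b\smat{p^s}i01\bigr]$ is a well-defined map to the quotient of $\cH(X_s,\cO/p^s)$ on which $\langle a\rangle=a^r$. It commutes with $U_p$, and $n_sm_s=U_p^s$. Take $\tilde\psi=\alpha^{-s}\psi n_s$.
\end{proof}

\section{Theta elements and Heegner classes}

\subsection{Coefficients}
Let $\mathbb H$ be the $\cO$-algebra generated by $U_p$, the $\langle a\rangle$ and the $T_q$ with $q\nmid Npd$. We treat two cases together.

\begin{itemize}
\item[(I)] $\I=\cO$ and $\T=T$, with $T_q\mapsto q^{-r}a_q(f)$, $U_p\mapsto\alpha_f$ and $\langle a\rangle\mapsto a^r$.
\item[(II)] $D=1$, and $\I$, $\T$ are as in Theorem \ref{C}.
\end{itemize}

In case (II), $X_s$ is the quotient of $X(\Gamma_0(N)\cap\Gamma_1(p^s))\otimes\Q(\mu_{p^s})$ by the centre. So the component of $\varprojlim_s\cH(X_s,\cO)$ belonging to $f$ is the self-dual twist of Hida's Tate module. It is free of rank two over Hida's Hecke algebra, and $\T$ is its base change to $\I$ \cite[\S2.1]{Ho2}.

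In both cases we have a homomorphism $\mathbb H\to\I$ and a filtration $\T^\pm$ by free modules of rank one. The group $G_{\Q_p}$ acts on $\T^-$ through the character $\eta$ of $\Q_p^\times$ with $\eta(p)=U_p$ and $\eta(a)=\langle a\rangle$, and on $\T^+$ through $\chi\eta^{-1}$. For indefinite $d$, the ordinary part of $\cH(X_s,\cO)$ has a filtration with torsion-free graded pieces and the same two characters \cite{Wi}. These characters are residually distinct on inertia, as one sees by evaluating at $-1$.

Put $R=\I[\![\Gamma]\!]$, a normal local domain. Let $\Psi:G_K\to R^\times$ be the inverse of the tautological character, and set $\bT=\T\otimes_\I R(\Psi)$. Let $\spe:R\to\cO$ be specialization at $f$ and the trivial character of $\Gamma$, with kernel $\fP_0$. For $v\mid p$, let $J_v\subset R$ be the ideal generated by the elements $\eta\Psi(\sigma)-1$ with $\sigma\in G_{K_v}$.

\begin{lemma}\label{atp}
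The ideal $J_v$ lies neither in $\fP_0$ nor in a prime of height at most one. The module $H^1(K_v,\bT^-)$ is torsion-free, and $H^2(K_v,\bT^+)$ is pseudo-null.
\end{lemma}

\begin{proof}
We claim that $\eta_f=\spe\circ\eta$ is non-trivial on $G_{K_v}\cap\ker\Psi$. Otherwise $\eta_f|_{G_{K_v}}$ extends to a character of $\Gamma$. This character is anticyclotomic and locally algebraic, so it comes from a Hecke character of weight $0$. But $\alpha_fp^{-r}$ has complex absolute value $p^{1/2}$, a contradiction.

Thus $J_v$ contains an element of $\I$ outside $\fP_0$. It also contains an element $u\gamma-1$ with $u\in\I^\times$ and $1\neq\gamma\in\Gamma$. The first assertion follows. For $0\neq c\in R$, the $c$-torsion of $H^1(K_v,\bT^-)$ is a quotient of $(R/c)[J_v]$, which vanishes because $R$ is normal. Lastly, $H^2(K_v,\bT^+)\simeq R/J_v^\iota$ by local duality.
\end{proof}

\subsection{Special elements}\label{special}

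\begin{definition}
Let $A$ be a finite quotient of $\I$. An \emph{$A$-form} of discriminant $d$ is an $\mathbb H$-linear map $\psi$ on $\cH(X_s,\cO)$, for some $s$, whose image generates the target over $A$. The target is $A$ if $d$ is definite. If $d$ is indefinite, the target is $\T\otimes A$ and we require $\psi$ to be $G_\Q$-equivariant.
\end{definition}

Let $\mathcal G=\widehat K^\times/K^\times\widehat\Q^\times\prod_{q\neq p}\cO_{K,q}^\times$, so that $\Gamma=\mathcal G/\mathcal G_\tors$. Let $\mathcal G_n$ be the ring class group of conductor $p^n$ and $\Gamma_n$ its quotient by the image of $\mathcal G_\tors$. We have
\[
t^{-n}\bigl(1+ip^n\sqrt{-D_K}\bigr)t^n=\smat1i{-ip^{2n}D_K}1=:u_i .
\]
Let $n\geq s$. Then $[at^n]\in X_s$ depends only on the class of $a$ in $\mathcal G_n$, and the $u_it$ with $i\bmod p$ represent $\cK_st\cK_s/\cK_s$. So the trace of $[t^{n+1}]$ from $\mathcal G_{n+1}$ to $\mathcal G_n$ is $U_p[t^n]$. We may therefore define
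\[
z(\psi)=\varprojlim_nU_p^{-n}\,\psi\Bigl(\sum_{a\in\mathcal G_n}[at^n]\otimes\Psi(a)\Bigr),
\]
where $\Psi(a)$ is taken in $\cO[\Gamma_n]$. For definite $d$ this lies in $A[\![\Gamma]\!]$. For indefinite $d$ we apply $\psi$ to the Abel--Jacobi class of the divisor, and obtain an element of $H^1(K,\bT\otimes_\I A)$.

Let $A_j$ be the quotient of $\I$ by the $j$-th power of its maximal ideal. We have compatible $A_j$-forms $\psi_j$ of discriminant $D$. In case (I) they are the reductions of $\phi_f^\sharp m_j$, by Lemma \ref{control}. In case (II) they come from the definition of $\T$. Put
\[
z=\varprojlim_jz(\psi_j).
\]

In case (II), the points $[t^n]\in X_s$ are those of \cite[\S2.2]{Ho2}: an elliptic curve of conductor $p^n$, with the kernel of its isogeny to conductor $p^{n-s}$. So $z$ is $\mathfrak z_\infty$, up to a unit.

In case (I), let $Q_n=x^2+p^{2n}D_Ky^2$. The polynomial $Q_n^r$ is fixed by $t^{-n}K_p^\times t^n$, and $Z_n=[t^n,Q_n^r]$ is the Gross point, or the class of the Heegner cycle, of conductor $p^n$. This description makes sense integrally for every $p$. On $X_\Iw$ these symbols satisfy the trace relation above for all $n\geq1$, and they are congruent to $m_s[t^n]$ modulo $p^s$ for $n\geq s$. Moreover
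\[
\phi_f^\sharp[t^n,Q_n^r]=\phi_f(Z_n)-\alpha^{-1}p^{k-2}\phi_f(Z_{n-1}).
\]
Hence $z$ is the usual limit of regularized Gross points or Heegner cycles (cf.\ \cite[\S\S3--4]{LPV}): it is $\theta_\infty^\iota$ or $\kappa_\infty$.

The same construction attaches $z_g\in\Lambda$ to an eligible $g$ in the definite setting. Let $Z_K$ be the trace of $Z_0$ over $\mathcal G_0$. Of the $p+1$ terms in $T_pZ_0$, there are $p-\chi_K(p)$ conjugates of $Z_1$, and the others are $p^r$ times conjugates of $Z_0$. Since $r\geq1$, the value at the trivial character is
\begin{equation}\label{triv}
z_g(\mathbf1)\doteq(1-p^r/\alpha)(1-\chi_K(p)p^r/\alpha)\,\phi_g(Z_K)\doteq\phi_g(Z_K).
\end{equation}

\subsection{Non-vanishing}
The following argument is Vatsal's \cite{Va}, in the form given in \cite[\S5]{ChH1}.

\begin{proposition}\label{vatsal}
If $\psi$ is an $\F$-form of definite discriminant, then $z(\psi)\neq0$.
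\end{proposition}

\begin{proof}
The image in $\mathcal G$ of the ideles trivial at $p$ is $\bigoplus_{q\neq p}K_q^\times/\Q_q^\times\cO_{K,q}^\times$. Its torsion subgroup $\mathcal G'$ has as an $\F_2$-basis the uniformizers $\varpi_q\in K_q$ at the primes $q\mid D_K$, $q\neq p$. Let $\tau_1,\dots,\tau_e$ be ideles representing $\mathcal G_\tors/\mathcal G'$. Put $\psi'=\prod_q(1+\varpi_q)\psi$, where $\varpi_q$ acts by right translation. For large $n$, the coefficients of $z(\psi)$ in $\F[\Gamma_n]$ are, up to a unit, the sums $\sum_i\psi'[\tau_iat^n]$.

By Theorem \ref{ihara}, $\psi'\neq0$. It is not Eisenstein, so it is non-constant on some fibre of the reduced norm map of its Shimura set. The operators $\langle a\rangle$ permute these fibres transitively, so it is non-constant on all of them.

The $\tau_i$ are pairwise distinct modulo the ideles with $p$-component in $K^\times\Q_p^\times$. In this situation \cite[Corollary 2.10]{CV} says that, for large $n$, the set of tuples $([\tau_iat^n])_i$ with $a\in\widehat K^\times$ is a union of products of fibres of the reduced norm. We can therefore change the first term of the sum and keep the others. So some coefficient is non-zero.
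\end{proof}

\section{Explicit reciprocity laws}

\subsection{Admissible primes}
Let $A$ be a finite quotient of $\I$. A prime $\ell\nmid NpD_K$ is \emph{$A$-admissible} of sign $\epsilon=\pm1$ if $\ell\not\equiv\pm1\pmod p$ and $T_\ell=\epsilon(\ell+1)$ in $A$. We allow $\ell$ to split in $K$. If $\ell$ is inert, then $\Psi$ is trivial on $G_{K_\ell}$, and $\T\otimes A=A\oplus A(1)$ over $K_\ell$. Accordingly
\[
H^1(K_\ell,\bT\otimes A)=H^1_{\mathrm{fin}}\oplus H^1_{\mathrm{ord}}.
\]
Both summands, as well as the local $H^0$ and $H^2$, are free of rank one over $A[\![\Gamma]\!]$, and they commute with change of coefficients.

Let $L$ be the compositum of $K_\infty$ and the field cut out by $\T$.

\begin{lemma}\label{elements}
\begin{enumerate}
\item Given a sign $\epsilon$ and an element of $\Gal(K/\Q)$, there is a lift $\sigma\in\Gal(L/\Q)$ of that element, of finite order prime to $p$, with eigenvalues $\epsilon$ and $\epsilon u$ on $\T$, where $u=\chi(\sigma)\not\equiv\pm1\pmod p$.
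\item Some central element of $\Gal(L/\Q)$ fixes $K_\infty$ and acts on $\T$ by a scalar $\lambda\in\Z_p^\times$ with $\lambda^2\not\equiv1\pmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\bar\rho$ over $\F_0$. The map $\Gal(L/\Q)\to\GL_2(\F_0)\times\Gal(K/\Q)$ has pro-$p$ kernel. As $\SL_2(\F_0)$ is perfect, the image consists of all $(\gamma,c)$ such that $(\det\gamma,c)$ lies in $\Gal(K(\mu_p)/\Q)$. For each $c$ we can take $\det\gamma\neq\pm1$, since $K\subset\Q(\mu_p)$ forces $p\geq7$. For $c=1$ we can take for $\gamma$ any scalar in $\F_p^\times$. Now lift suitable diagonal matrices to elements of order prime to $p$.
\end{proof}

\subsection{Level raising}
The two laws below are those of \cite{BD}; see \cite{Wa} for higher weight with $p>k+1$. We raise the level of a given map $\psi$, and make no claim that the result is unique. This is why multiplicity one is not needed.

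\begin{theorem}\label{laws}
Let $\psi$ be an $A$-form of discriminant $d$, and let $\ell\nmid d$ be an inert $A$-admissible prime. There is an $A$-form $\psi_\ell$ of discriminant $d\ell$ with the following property, for a suitable basis of the local cohomology.
\begin{enumerate}
\item If $d$ is definite, then $\loc_\ell z(\psi_\ell)\in H^1_{\mathrm{ord}}$ equals $z(\psi)$.
\item If $d$ is indefinite, then $\loc_\ell z(\psi)\in H^1_{\mathrm{fin}}$ equals $z(\psi_\ell)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H$ and $H'$ be the modules $\cH(X_s,\cO)$ of discriminants $d$ and $d\ell$.

(1) By (R2), the Jacobian of discriminant $d\ell$ has split toric reduction over $K_\ell$. Let $\mathbb X$ be its character group and $\Phi=\mathbb X^\vee/\mathbb X$ its component group, tensored with $\cO$ and localized at $\fm$. We have
\begin{equation}\label{toric}
0\longrightarrow\mathbb X^\vee(1)\longrightarrow H'\longrightarrow\mathbb X\longrightarrow0 .
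\end{equation}
By Raynaud's description, $\Phi$ is the cokernel of $\smat{-\ell-1}{T_\ell}{T_\ell}{-\ell-1}$ on $H\oplus H$. So $(\psi,\epsilon\psi)$ factors through $\Phi$. It gives an $\mathbb H$-linear map $\mu:\mathbb X^\vee\to A$ whose image generates $A$.

Let $\fh$ be the algebra generated by the good $T_q$ on $H'$, and let $\rho_\fh$ be its Galois representation \cite{Ca}. The action of $\fh[G_\Q]$ on $H'$ factors through its quotient $\mathrm M_2(\fh)$, as can be checked after inverting $p$. Hence $H'=\rho_\fh\otimes_\fh\mathcal N$ for an $\mathbb H$-module $\mathcal N$. In \eqref{toric}, the submodule is the $\ell^2$-eigenspace of a lift of $\Frob_\ell^2$, so $\mathcal N\simeq\mathbb X^\vee$. The existence of $\mu$ shows that the eigenvalues define a homomorphism $\fh\to A$, and comparing traces gives $\rho_\fh\otimes A\simeq\T\otimes A$. Put $\psi_\ell=\mathrm{id}\otimes\mu$.

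By rigid uniformization, the Kummer class of a point over $K_\ell$ comes from an element of $H^1(K_\ell,\mathbb X^\vee(1))=\mathbb X^\vee$ that lifts its image in $\Phi$. Now (R3) gives the formula.

(2) Work over $\F_{\ell^2}$. By (R1), the Abel--Jacobi map on supersingular divisors is an $\mathbb H$-linear map $H'\to H^1(\F_{\ell^2},H)$. Let $\psi_\ell$ be its composite with the map to $H^1(\F_{\ell^2},\T\otimes A)\simeq A$ induced by $\psi$. The formula follows from (R3). To see that $\psi_\ell$ is an $A$-form, it suffices to show that $H'\to H^1(\F_{\ell^2},H)$ is onto, a fact that goes back to Ihara and Ribet.

Suppose that it is not. By class field theory there is a class $c\in H^1(Y,\F)_\fm$, non-zero over $\overline\F_\ell$, whose torsor $Z$ splits at every supersingular point. Frobenius gives an isomorphism $Z\simeq(\varphi^2)^*Z$, which is then the identity over those points. On the reduction of $X_s(\ell)$ we have $\pi_1=(1,\varphi)$ and $\varphi\pi_2=(\varphi^2,\varphi)$. So this isomorphism on the first copy of $Y$ glues with the identity on the second, and $\pi_1^*c=\pi_2^*\varphi^*c$. Passing to the geometric generic fibre contradicts Theorem \ref{ihara}.
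\end{proof}

As in Cornut's work \cite{Co}, non-vanishing passes from sets to curves.

\begin{corollary}\label{nonzero}
The element $z$ is non-zero. More precisely, it has non-zero image in $\F[\![\Gamma]\!]$, under reduction in the definite setting and under $\loc_\ell$ in the indefinite one, for any inert $\F$-admissible prime $\ell$.
\end{corollary}

\begin{proof}
Such primes exist by Lemma \ref{elements}. Apply Theorem \ref{laws}(2) and Proposition \ref{vatsal}.
\end{proof}

\begin{lemma}\label{local}
Let $\psi$ be an $A$-form of indefinite discriminant $d$. The class $z(\psi)$ is unramified outside $Npd$, and it lies in $H^1_{\mathrm{ord}}$ at each $A$-admissible $\ell\mid d$. For $v\mid p$, its image in $H^1(K_v,\bT^-\otimes A)$ is killed by $J_v^2$.
\end{lemma}

\begin{proof}
The first assertion follows from good reduction, and the second from \eqref{toric} and rigid uniformization. For the third, let $H^\pm$ be the graded pieces at $p$ of the ordinary part of $\cH(X_s,\cO)$. Their characters are residually distinct, so $\psi(H^+)\subset\T^+\otimes A$. It is therefore enough to consider the image $c$ of a Kummer class in $H^1(K_v,W)$, where $W=H^-\otimes\cO[\Gamma_n](\Psi)$.

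After inverting $p$, the class $c$ lies in $H^1_f$. As $W$ is potentially unramified, this is the unramified cohomology, which is killed by every $\eta\Psi(\sigma)-1$. The torsion of $H^1(K_v,W)$ is a quotient of $H^0(K_v,W\otimes F/\cO)$, so it is killed by these elements too.
\end{proof}

\section{Selmer groups and bipartite Euler systems}

\subsection{Selmer complexes}\label{complexes}
Fix a non-principal ultrafilter on the positive integers. ``For most $j$'' means for all $j$ in some member of it. Following \cite{Sw}, we let auxiliary primes vary in sequences. An \emph{ultraprime} is a sequence $\bl=(\ell_j)$ in which $\ell_j$ is $A_j$-admissible. A \emph{chain} $S$ is a finite ordered list of inert ultraprimes whose $j$-th terms are distinct for each $j$. We write $S_j$ for the product of these terms, and call $S$ definite or indefinite as $DS_j$ is.

Let $\Sigma$ be the set of places of $K$ dividing $ND_K$ but not $p$, and let $\mathfrak M$ be the maximal ideal of $R$. For $W=\bT/\mathfrak M^a$ with $a\leq j$, let $C(S_j,W)$ be the Selmer complex \cite[Chapter 6]{Ne} unramified outside $\Sigma$, $p$ and $S_j$, with the following local conditions:
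\begin{itemize}
\item at $v\in\Sigma$, all cochains;
\item at $v\mid p$, the cochains with values in $W^+$;
\item at $\ell\mid S_j$, the complex $[C^0\to Z^1_{\mathcal F}]$, where $Z^1_{\mathcal F}$ consists of the cocycles with class in $\mathcal F=H^1_{\mathrm{ord}}$.
\end{itemize}
Take the ultraproduct over $j$ and then the inverse limit over $a$, and call the result $C(S)$. Without local conditions, the same process defines the \emph{patched} cohomology groups of \cite[\S2]{Sw}.

The terms of $C(S_j,W)$ are exact in the coefficients, so $C(S)$ is a complex of flat $R$-modules. Its cohomology modulo $\mathfrak M$ is finite, because the number of factors of $S_j$ is fixed. It lies in degrees $1$ and $2$, because $\bar\rho|_{G_K}$ is irreducible. The global Euler characteristic cancels the one at $p$. Hence
\begin{equation}\label{matrix}
C(S)\simeq\bigl[R^n\xrightarrow{\ \mathsf M(S)\ }R^n\bigr]\quad\text{in degrees $1$ and $2$}.
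\end{equation}
For each open ideal $\mathfrak a$, we have $C(S)\otimes R/\mathfrak a\simeq C(S_j,\bT/\mathfrak a)$ for most $j$.

Suppose that $S\bl$ is a chain. Taking $\mathcal F=0$, $H^1_{\mathrm{fin}}$, $H^1_{\mathrm{ord}}$ or $H^1$ at $\bl$ gives complexes $C_0$, $C(S)$, $C(S\bl)$ and $C_1$. If $C$ is either of the middle two, there are exact triangles
\begin{equation}\label{triangles}
C_0\to C\to R[-1],\qquad C\to C_1\to R[-1].
\end{equation}

Let $\mathcal P$ consist of $\fP_0$ and the primes of $R$ of height at most one, and write $k(\fP)$ for the residue field at $\fP$. For $v\in\Sigma$ we have $R\Gamma(K_v,V)=0$ by purity. So $R\Gamma(K_v,\bT)$ is acyclic at $\fP_0$ and at $(0)$. For $\fP\in\mathcal P$ and any of our complexes $C$, put
\[
\bar C_\fP=\mathrm{Cone}\Bigl(C_\fP\to\bigoplus_{v\in\Sigma}H^2(K_v,\bT)_\fP[-2]\Bigr)[-1].
\]

\begin{lemma}\label{duality}
Let $\fP\in\mathcal P$.
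\begin{enumerate}
\item The functor $R\Hom(-,R_\fP)[-3]$ preserves $\bar C(S)_\fP$ and exchanges $\bar C_{0,\fP}$ with $\bar C_{1,\fP}$. These complexes are perfect in degrees $1$ and $2$.
\item $H^1(\bar C(S)_\fP\otimes^Lk(\fP))$ injects into the patched group $H^1(K,\bT\otimes k(\fP))$.
\item $H^1(C(\emptyset))=\mathcal S(\T)$. If $\fP$ has height at most one, $H^2(\bar C(\emptyset)_\fP)\simeq\mathcal X(\T)_\fP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Complex conjugation identifies the cohomology of $\bT$ with that of its Tate dual $\T\otimes R(\Psi^{-1})$. The conditions at $p$, and $H^1_{\mathrm{fin}}$ and $H^1_{\mathrm{ord}}$, are their own orthogonal complements. Global duality \cite[Theorem 6.3.4]{Ne} thus relates the full condition at $\Sigma$ to the zero condition, for each $a$ and $j$. It is given by cup product, so it passes to the limit.

In $\bar C_\fP$ the condition at $v\in\Sigma$ is $H^1(K_v,\bT)_\fP[-1]$. The local complex vanishes unless $\fP$ has height one. In that case its cohomology is torsion over the valuation ring $R_\fP$, and local duality exchanges $H^1$ and $H^2$. So this condition is also its own orthogonal complement. This proves the dualities in (1).

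The cones of the local conditions, tensored with $k(\fP)$, have no cohomology in degrees $\leq0$. This follows from Lemma \ref{atp} at $p$, from projective dimension $\leq1$ at $\Sigma$, and from freeness at the auxiliary primes. We get (2), and the vanishing of the cohomology over $k(\fP)$ in degrees $\leq0$. Duality gives the vanishing in degrees $\geq3$, which completes (1).

Part (3) follows from Poitou--Tate duality and Lemma \ref{atp}. Note that at $v\in\Sigma$ prime to $N$, all of $H^1(K_v,\bT)$ is unramified.
\end{proof}

We will need the terms removed at $\Sigma$. For a newform $g$ and $v\nmid p$, put $e_v(g)=\det(1-\Frob_v\mid V_g(-1)_{I_v})$, the inverse of the Euler factor at the centre. If $q\,\|\,N_g$, a generator of tame inertia at $q$ acts on $T_g$ by $\smat1{c_q(g)}01$ in a suitable basis, with $c_q(g)\neq0$. For such a $q$ inert in $K$, local duality gives $H^2(K_q,T_g)=T_g(-1)_{G_{K_q}}$, and so
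\begin{equation}\label{tam}
\len H^2(K_q,T_g)=\ord c_q(g)+\ord e_q(g),\qquad e_q(g)=1-q^{-2}.
\end{equation}

\begin{lemma}\label{euler}
\begin{enumerate}
\item Let $q\neq p$, and let $g$ be a newform whose conductor at $q$ divides that of $f$. Suppose that $T_g\equiv T\pmod{\varpi^m}$. There is a constant $c$, depending only on $f$ and $q$, such that for $m>c$ the two conductors are equal and $e_v(g)\equiv e_v(f)\pmod{\varpi^{m-c}}$ for $v\mid q$ unramified over $\Q$.
\item The characteristic ideal of $\bigoplus_{v\in\Sigma}H^2(K_v,\bT)$ has a generator $E\in R$ with $\spe(E)=\prod_{q\mid D}c_q(f)\prod_{v\in\Sigma}e_v(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Swan conductors agree, so $(T_g)_{I_q}$ has rank at least that of $T_{I_q}$. These modules are isomorphic modulo $\varpi^m$. If $\varpi^c$ kills the torsion of $T_{I_q}$, their ranks are therefore equal, and their free quotients are isomorphic modulo $\varpi^{m-c}$.

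(2) For $v\mid D$ we are in case (I), $\Psi$ is trivial at $v$, and \eqref{tam} applies. For $v\nmid D$, the group $H^2(K_v,\bT)$ is the cokernel of $1-\Frob_v$ on $\bT(-1)_{I_v}$. Let $E_v\in R$ be the determinant of this map over the fraction field. We check that $E_v$ generates the characteristic ideal. This is clear for $v\mid D_K$, where $\bT$ is unramified. For $v\mid M$ it is clear at the height one primes $\fP$ with $\fP\cap\I=0$. At the others both sides are trivial, because $\Psi(\Frob_v)\neq1$.

Finally, all arithmetic specializations of $\T$ have tame conductor dividing $N$. As in (1), the generic rank of $\T_{I_v}$ is then the rank of $T_{I_v}$. Hence $\spe(E_v)=e_v(f)$.
\end{proof}

\subsection{The adjoint Selmer group}\label{adjoint}
Let $S$ be a list of distinct ultraprimes, not necessarily inert. We form in the same way a complex $C^{\mathrm{ad}}(S)$ of $\cO$-modules, for $\ad T$ over $\Q$. Let $\mathfrak n\subset\mathfrak b\subset\ad T$ be the nilpotent and Borel subalgebras attached to $T^+$ at $p$, or to the $\epsilon\ell$-eigenline of Frobenius at an admissible prime $\ell$. The local conditions are as follows.
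\begin{itemize}
\item Below $\Sigma$ we take all cochains. Here $h^1=h^0$ over $F$, since $H^0(\Q_q,\ad V(1))=0$ by genericity.
\item At $\ell\mid S_j$ we take $[C^0\to Z^1_{\mathcal F}]$ with $\mathcal F=H^1(\Q_\ell,\mathfrak n)$. This line is complementary to the unramified line, and $h^0=1$.
\item At $p$ we take the $\mathfrak b$-valued cochains whose image in $\mathfrak b/\mathfrak n$ is inflated from $G_{\Q_p}/I_p$. Over $F$, the cohomology of $\mathfrak n$ is a line in degree one, equal to $H^1_f$, because $k-1\geq2$. It follows that this complex has $H^0=H^0(\Q_p,\ad V)$, $H^1=H^1_f(\Q_p,\ad V)$, of dimension $h^0+1$, and $H^2=0$.
\end{itemize}
Thus $H^1(C^{\mathrm{ad}}(S))\otimes F$ is a Selmer group in the patched $H^1(\Q,\ad V)$. Let $a(S)$ be its dimension. In the Greenberg--Wiles formula the contributions of $p$ and $\infty$ cancel. So the dual Selmer group, in the patched $H^1(\Q,\ad V(1))$, has dimension $a(S)$ too.

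\subsection{Rank lowering}

\begin{lemma}\label{cheb}
Let $\fP\in\mathcal P$. Choose at most one non-zero class in each of four spaces: the patched groups $H^1(K,\bT\otimes k(0))$ and $H^1(K,\bT\otimes k(\fP))$, the adjoint Selmer group of $S$, and its dual. There is an inert ultraprime, disjoint from $S$, at which all the chosen classes are non-zero. If only the last two spaces are used, there is also a split one of sign $-1$.
\end{lemma}

\begin{proof}
By Shapiro's lemma, each class lies in a patched $H^1(\Q,W)$, where $W$ is $\ad V$, $\ad V(1)$ or the induction of a fibre of $\bT$. A non-zero multiple of it is represented by cocycles $c_j$ with values in larger and larger finite quotients of a lattice. Then $c((g_j))=\lim c_j(g_j)$ is a cocycle on the abstract group $G_\Q^{\mathbb N}$, and it is not a coboundary.

We claim that $c$ is non-zero on $H=G_L^{\mathbb N}$. Otherwise it comes from $\Gal(L/\Q)^{\mathbb N}$. If $W\neq\ad V$, the central element of Lemma \ref{elements}(2) acts on $W$ by a scalar other than $1$, so this is impossible. Suppose that $W=\ad V$. For each $a$ and most $j$, the cocycle $c_j$ modulo $\varpi^a$ factors through $\Gal(L/\Q)$, and there are only finitely many such cocycles. So $c$ is an ordinary continuous class, and it lies in $H^1_f(\Q,\ad V)$. But this group vanishes for every newform without complex multiplication \cite{NT}. The claim follows.

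Thus $c(H)$ spans a non-zero $G_\Q$-submodule $W'\subset W$. Take $\sigma$ as in Lemma \ref{elements}(1), with the required restriction to $K$. The modules $\ad V$ and $\ad V(1)$ are irreducible, and so is an induced module on which $\Psi$ is non-trivial. On each of these, $\sigma$ has the eigenvalue $1$ for either sign. If $\Psi$ is trivial modulo $\fP$, then $W$ is the sum of $\T\otimes k(\fP)$ and its twist by $\chi_K$, and we choose the sign so that $\sigma$ has the eigenvalue $1$ on $W'$.

As $\sigma$ acts semisimply, the homomorphism $H\to W/(\sigma-1)W$ induced by $c$ is non-zero. So the set of $h\in H$ with $c(h\sigma)\in(\sigma-1)W$ lies in a coset of a subgroup of index at least $p\geq5$. By B.~H.~Neumann's lemma, four such cosets do not cover $H$. Take $h=(h_j)$ outside them. By Chebotarev's theorem, choose $\ell_j\nmid S_j$ with Frobenius $h_j\sigma$ in the finite Galois extension of $\Q$ cut out by $K$, $\bT/\mathfrak M^j$ and the cocycles $c_j$.
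\end{proof}

For a chain $S$, let $r_\fP(S)=\dim H^1(\bar C(S)_\fP\otimes^Lk(\fP))$.

\begin{lemma}\label{lower}
Adding an ultraprime $\bl$ to $S$ raises each of $r_\fP$ and $a$ by at most one.
\begin{enumerate}
\item If $\loc_{\bl}$ is non-zero on $H^1(\bar C(S)_\fP\otimes^Lk(\fP))$, then $r_\fP(S\bl)=r_\fP(S)-1$, and $\loc_{\bl}$ vanishes on $H^1(\bar C(S\bl)_\fP\otimes^Lk(\fP))$.
\item If $\loc_{\bl}$ is non-zero on the adjoint Selmer group of $S$ and on its dual, then $a(S\bl)=a(S)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion holds because the new local condition is a line. In (1), work over $k(\fP)$. Duality and \eqref{triangles} give $h^1(\bar C_1)=h^2(\bar C_0)=h^1(\bar C_0)+1$. The hypothesis then forces $H^1(\bar C_1)=H^1(\bar C(S))$, and so $H^1(\bar C(S\bl))=H^1(\bar C_0)$. In (2), reciprocity against the dual class shows that relaxing the condition at $\bl$ does not enlarge the Selmer group. So the Selmer group of $S\bl$ is the kernel of $\loc_{\bl}$ on that of $S$.
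\end{proof}

\subsection{The Euler system bound}
Let $S$ be a chain. Apply Theorem \ref{laws} to $\psi_j$ at the primes of $S_j$, in order, fixing the choices once and for all. This gives $A_j$-forms $\psi_{j,S}$. Let $z(S)$ be the limit of the $z(\psi_{j,S})$ along the ultrafilter, so that $z(\emptyset)=z$. If $S$ is definite, then $z(S)\in R$. If $S$ is indefinite, Lemmas \ref{local} and \ref{atp} show that $z(S)$ lies in the torsion-free module $H^1(C(S))$.

Of the chains $S$ and $S\bl$, let $S^i$ be the indefinite one and $S^d$ the definite one. By Theorem \ref{laws},
\begin{equation}\label{rec}
\loc_{\bl}:H^1(C(S^i))\longrightarrow R\quad\text{sends $z(S^i)$ to $z(S^d)$}.
\end{equation}
Call $S$ \emph{good} if $z(S')\neq0$ for every initial segment $S'$ of $S$, including $S$. The empty chain is good by Corollary \ref{nonzero}.

\begin{lemma}\label{rank}
If $S$ is good, then $r_0(S)$ is $0$ when $S$ is definite, and $1$ when $S$ is indefinite.
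\end{lemma}

\begin{proof}
Let $S$ be definite with $r_0(S)>0$. By Lemmas \ref{cheb} and \ref{lower}, there is an $\bl$ such that $\loc_{\bl}$ vanishes on $H^1(C(S\bl))$. This contradicts \eqref{rec}. If $S$ is indefinite, choose $\bl$ with $\loc_{\bl}z(S)\neq0$. Then $S\bl$ is good and definite, and $r_0(S)=r_0(S\bl)+1=1$.
\end{proof}

\begin{lemma}\label{chains}
For each $\fP\in\mathcal P$ there are arbitrarily long good definite chains $S$ such that $\bar C(S)_\fP$ is acyclic and $a(S)\leq1$.
\end{lemma}

\begin{proof}
Extend a good chain $S$ repeatedly by Lemma \ref{cheb}. As classes take $z(S)$ if $S$ is indefinite, a class counted by $r_\fP(S)$ if $r_\fP(S)>0$, and an adjoint class and a dual one if $a(S)>0$. The chain stays good, by \eqref{rec}. By Lemma \ref{lower}, each of $r_\fP$ and $a$ drops by one when it is positive, and rises to at most one when it is zero. So $a\leq1$ from some point on, and $r_\fP=0$ infinitely often. When $r_\fP(S)=0$, the complex $\bar C(S)_\fP$ is acyclic, and $S$ is definite by Lemma \ref{rank}.
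\end{proof}

For $S$ good and $\fP$ of height one, let $i_\fP(S)$ be the length at $\fP$ of $R/Rz(S)$ or of $H^1(C(S))/Rz(S)$, according as $S$ is definite or not. Put
\[
d_\fP(S)=2\,i_\fP(S)-\len H^2(\bar C(S)_\fP)_\tors .
\]
The next result is a version of Howard's rigidity theorem \cite{Ho1}.

\begin{proposition}\label{rigid}
The integer $d_\fP=d_\fP(S)$ does not depend on the good chain $S$, and $d_\fP\geq0$.
\end{proposition}

\begin{proof}
Let $S\bl$ be good, and localize at $\fP$. By Lemma \ref{rank}, $H^1(\bar C(S^d))=0$ and $H^1(\bar C(S^i))$ is free of rank one. By \eqref{triangles}, $H^1(\bar C_1)$ has rank one and contains $H^1(\bar C(S^i))$ with torsion-free quotient. So these two modules are equal. Let $\beta\in R_\fP$ be the image of a generator under $\loc_{\bl}$, and let $n=\len R_\fP/\beta$. By \eqref{rec}, $i_\fP(S^d)=i_\fP(S^i)+n$. The triangles \eqref{triangles} give exact sequences
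\begin{gather*}
0\to R_\fP/\beta\to H^2(\bar C_0)\to H^2(\bar C(S^i))\to0,\\
0\to R_\fP/\beta\to H^2(\bar C(S^d))\to H^2(\bar C_1)\to0 .
\end{gather*}
By Lemma \ref{duality}(1), the torsion submodules of $H^2(\bar C_0)$ and $H^2(\bar C_1)$ have the same length. Hence
\[
\len H^2(\bar C(S^d))=\len H^2(\bar C(S^i))_\tors+2n,
\]
and $d_\fP(S^d)=d_\fP(S^i)$. By induction $d_\fP(S)=d_\fP(\emptyset)$ for all good $S$. For a chain as in Lemma \ref{chains}, $d_\fP(S)=2i_\fP(S)\geq0$.
\end{proof}

\section{Central values in rank zero}

In this section $g$ is an eligible newform of level $N_g=M'd$. The prime factors of $M'$ split in $K$, and $d$ is a product of $2n+1$ distinct inert primes. We assume that \emph{at least $n$ of these are $\not\equiv\pm1\pmod p$}. Let $\Sigma_g$ be the set of places of $K$ dividing $N_gD_K$ but not $p$. Let $C_g$ be the Selmer complex of $T_g$ over $K$, with all cochains at $\Sigma_g$ and the cochains of $T_g^+$ at $p$. Our aim is the following formula.

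\begin{theorem}\label{rankzero}
If $H^2(C_g)$ is finite, then
\[
\len H^2(C_g)=2\ord z_g(\mathbf1)+\sum_{q\mid d}\ord c_q(g)+\sum_{v\in\Sigma_g}\ord e_v(g).
\]
\end{theorem}

\subsection{Congruence numbers}
For $d'\mid d$, let $H(d')$ be the ordinary part of $\cH(X,\sL)$ in discriminant $d'$ and Eichler level $N_g/d'$. It is self-dual by Lemma \ref{control}(2). So the surjection $\phi=\phi_g$ on $H(d')$ has an adjoint $\phi^*$, which is a split injection of $\cO$-modules. The composite $\phi\phi^*$ is a non-zero scalar $\xi(d')\in\cO$.

\begin{proposition}\label{RT}
We have $\xi(1)\doteq\xi(d)\prod_{q\mid d}c_q(g)$.
\end{proposition}

\begin{proof}
Order the prime factors of $d$ so that those in even positions are $\not\equiv\pm1\pmod p$. It is then enough to prove $\xi(d')\doteq c_q(g)\xi(d'q)$ when $d'$ is indefinite, and when $d'$ is definite and $q^2\not\equiv1\pmod p$. Of the pair $d'$, $d'q$, let $H^{\mathrm{ind}},\xi^{\mathrm{ind}},\phi$ refer to the indefinite member and $H^{\mathrm{def}},\xi^{\mathrm{def}}$ to the definite one. Put $c=c_q(g)$.

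By (R1) or (R2), the nodes of the curve modulo $q$ form the Shimura set. The theory of vanishing cycles (see \cite[\S\S1, 3]{Raj}) gives a Hecke-equivariant map $\nu:H^{\mathrm{ind}}\to H^{\mathrm{def}}$. Its image is the kernel of the map from $H^{\mathrm{def}}$ to the $H^2$ of the components, and the monodromy operator $\mathsf N$ satisfies $\langle\mathsf Nu,u'\rangle=\pm\langle\nu u,\nu u'\rangle$.

Let $e\in T_g$ generate $T_g/\ker\mathsf N$. The eigenvector $w=\nu\phi^*e$ is $\beta$ times a primitive eigenvector, for some $\beta\in\cO$. Then
\begin{equation}\label{PL}
\beta^2\xi^{\mathrm{def}}\doteq\langle w,w\rangle\doteq\langle\mathsf N\phi^*e,\phi^*e\rangle\doteq c\,\xi^{\mathrm{ind}}.
\end{equation}

Suppose that $d'$ is indefinite. The $H^2$ of the components is Eisenstein, so $\nu$ is onto. As $u$ varies, $\langle\nu u,w\rangle=\pm\langle\mathsf N\phi u,e\rangle$ runs through $\beta\cO$, and also through $c\cO$. Thus $\beta\doteq c$, and \eqref{PL} gives $\xi^{\mathrm{ind}}\doteq c\,\xi^{\mathrm{def}}$.

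Suppose that $d'$ is definite. The components are projective lines, so the image of $\nu$ is saturated. A lift of $\Frob_q^2$ acts by $q^2$ on $\ker\nu$ and trivially on the image. Since $q^2\not\equiv1$, the map $\nu$ identifies its fixed submodule with the image. Choose $e$ to be fixed by this lift. Then $\phi^*e$ is fixed and primitive, so $\beta$ is a unit, and \eqref{PL} gives $\xi^{\mathrm{def}}\doteq c\,\xi^{\mathrm{ind}}$.
\end{proof}

\subsection{Periods}
Write the class of $g(\tau)(\tau x+y)^{2r}d\tau$ as $\Omega^+\gamma^++\Omega^-\gamma^-$. Here $\gamma^\pm$ generate the eigenlines of complex conjugation in the lattice $\phi^*(T_g)\subset H(1)$. These are the canonical periods of $g$. Put $\|g\|^2=\int_{\Gamma_0(N_g)\backslash\mathfrak H}|g(u+iw)|^2w^{k-2}\,du\,dw$. Pairing the class with its conjugate gives Hida's formula
\begin{equation}\label{hida}
\|g\|^2\doteq\xi(1)\,\Omega^+\Omega^- .
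\end{equation}

The explicit form of Waldspurger's formula (\cite[\S3]{ChH1}; see also \cite{CST}) reads
\begin{equation}\label{wald}
\frac{\phi_g(Z_K)^2}{\xi(d)}\doteq D_K^{r+1/2}\,\frac{r!^2\,L(g/K,r+1)}{\pi^k\,\|g\|^2}.
\end{equation}
Here $\xi(d)$ is the Petersson norm of $\phi_g$ on the definite algebra. The underlying identity is one of complex numbers and is homogeneous in $\phi_g$, so it needs no hypothesis on $p$. The pairing on polynomials in \cite{ChH1} is ours. The test vector there is $D_K^{r/2}Q_0^r$ up to a power of $2$ and a root of unity, which accounts for the exponent of $D_K$.

With the sign prescribed by the parity of $r$, put
\[
\mathcal L(T_g)=\frac{r!\,L(g,r+1)}{(2\pi i)^{r+1}\Omega^\pm},\qquad
\mathcal L(T_g\otimes\chi_K)=D_K^{r+1/2}\,\frac{r!\,L(g\otimes\chi_K,r+1)}{(2\pi i)^{r+1}\Omega^\mp}.
\]
Combining \eqref{triv}, \eqref{hida}, \eqref{wald} and Proposition \ref{RT}, we find
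\begin{equation}\label{factor}
\mathcal L(T_g)\,\mathcal L(T_g\otimes\chi_K)\doteq z_g(\mathbf1)^2\prod_{q\mid d}c_q(g).
\end{equation}

\subsection{The cyclotomic main conjecture}
The following theorem completes work of Kato \cite{Ka}, Skinner--Urban \cite{SU}, Wan \cite{Wan} and Burungale--Castella--Skinner \cite{BCS}. We need it only on the branch containing the central point.

\begin{theorem}[Xu]\label{xu}
Let $p\geq5$. Let $h$ be a $p$-ordinary newform of even weight, trivial character and level prime to $p$, whose residual image contains $\SL_2(\F_p)$. The dual ordinary Selmer group of the self-dual twist $T_h$ over the cyclotomic $\Z_p$-extension of $\Q$ is torsion. Its characteristic ideal is generated by the corresponding branch of the $p$-adic $L$-function of $h$, in Kato's normalization \cite[\S\S16--17]{Ka}.
\end{theorem}

This is \cite[Theorem A]{Xu1}; the convention on branches is in \S2.2 there. Its hypothesis on the $p$-adic image holds for $p\geq7$, since that image contains a conjugate of $\SL_2(\Z_p)$ by \cite{Ma}. For $p=5$ we use \cite[Theorem C]{Xu2}, which asks only for residual absolute irreducibility over $\Q(\mu_p)$.

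Kato's periods come from a differential form and a Betti class that are good for one and the same lattice \cite[\S17.5]{Ka}. We use two facts about them. First, they agree up to units with the canonical periods. Indeed, by Ohta's Eichler--Shimura isomorphism (\cite{Oh}, \cite[Proposition 10.1.1]{KLZ}), the normalized newform is good for its eigenlattice in integral cohomology; in weight $>2$, $p$-stabilization identifies the ordinary parts with and without level at $p$. Second, twisting by a quadratic character $\chi'$ of conductor prime to $p$ changes them only by units, and exchanges them if $\chi'$ is odd. This is because the twisting correspondence is defined over a field unramified at $p$, and so takes good pairs to good pairs.

\begin{proof}[Proof of Theorem \ref{rankzero}]
By Shapiro's lemma, $C_g$ is the sum of the analogous complexes $C_\Q(W)$ over $\Q$, for $W=T_g$ and $W=T_g\otimes\chi_K$. By \eqref{factor}, it suffices to prove
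\begin{equation}\label{overQ}
\len H^2(C_\Q(W))=\ord\mathcal L(W)+\sum_q\ord e_q(W),
\end{equation}
where $q$ runs through the primes below $\Sigma_g$ and $e_q(W)$ is the local factor over $\Q$. Write $W=T_h$ or $W=T_h\otimes\omega^{(p-1)/2}$, where $h$ is $g$ or a quadratic twist of $g$, of level prime to $p$. The second case occurs only if $p\mid D_K$. By the interpolation formula \cite[Theorem 16.2]{Ka} and the two facts above, $\mathcal L(W)$ is, up to a unit, the value of the $p$-adic $L$-function of $h$ at the point corresponding to $W$. Here we use that the multiplier $(1-p^r/\alpha_h)^2$ is a unit.

Let $W=T_h$. Over the cyclotomic Iwasawa algebra, the Selmer complex is given by a square matrix, as in \eqref{matrix}. Its determinant generates the characteristic ideal of $H^2$. By Poitou--Tate duality, this ideal is the characteristic ideal of the dual Selmer group times those of the local groups $H^2$. The local group at $p$ is finite, because $\alpha_h$ is not a root of unity. The one at $q$ contributes the Euler factor, as in Lemma \ref{euler}(2). Apply Theorem \ref{xu} and specialize the matrix at the trivial character. This gives \eqref{overQ}.

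Let $W=T_h\otimes\omega^{(p-1)/2}$. The Hida family of $h$ is \'etale over weight space at $h$. So for large $i$ it contains newforms $h_i$ over $\cO$ of weight $k+(p-1)p^i$, converging to $h$. Their self-dual twists $T_{h_i}$ converge to $W$, because $\chi^{(p-1)p^i/2}$ tends to $\omega^{(p-1)/2}$. As $H^2(C_\Q(W))$ is finite, it has the same length as $H^2(C_\Q(T_{h_i}))$ for large $i$. The local factors converge, by the proof of Lemma \ref{euler}(1). The values $\mathcal L(T_{h_i})$ converge to $\mathcal L(W)$ up to units, because the two-variable $p$-adic $L$-function interpolates the one-variable ones with canonical periods \cite[\S\S3--4]{EPW}. So \eqref{overQ} follows from the first case.
\end{proof}

\section{Anticyclotomic Iwasawa main conjectures}

By Lemma \ref{chains}, we can fix a good definite chain $S$, with more terms than $D$ has prime factors, such that $C(S)_{\fP_0}$ is acyclic and $a(S)\leq1$. If $a(S)=1$, Lemmas \ref{cheb} and \ref{lower} give a split ultraprime $\boldsymbol q=(q_j)$ of sign $-1$ with $a(S\boldsymbol q)=0$. If $a(S)=0$, put $q_j=1$ and ignore what is said about $q_j$ below. A split prime is used because it does not affect the Selmer group over $K$: its residual Frobenius eigenvalues are $-1$ and $-q_j\neq1$, so
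\begin{equation}\label{invisible}
R\Gamma(K_v,\bar\rho)=0\quad\text{for }v\mid q_j.
\end{equation}

\subsection{Lifting to characteristic zero}

\begin{lemma}\label{hensel}
Let $\fh$ be a finite local $\cO$-algebra acting on a finite free $\cO$-module $\mathcal M$. Let $\psi\in\mathcal M\smallsetminus\varpi\mathcal M$ be an eigenvector modulo $\varpi^m$, with character $\fh\to\cO/\varpi^m$. Suppose that $\Omega_{\fh/\cO}\otimes_\fh\cO/\varpi^m$ has length at most $c$, where $c\geq2$ and $m>c^2$. Then $\mathcal M$ contains an eigenvector congruent to $\psi$ modulo $\varpi^{m-c^2}$.
\end{lemma}

\begin{proof}
Write $\fh=\cO[\![w_1,\dots,w_n]\!]/I$ with $n\leq c$, so that the character kills each $w_i$. By hypothesis there are $F_1,\dots,F_n\in I$ with $F_i\equiv\varpi^cw_i$ modulo $\varpi^m$ and terms of degree $\geq2$. As $m>2c$, Hensel's lemma gives a common zero $w^0\in\varpi^{m-c}\cO^n$ of the $F_i$. Write $F_i=\sum_lF_{il}\cdot(w_l-w_l^0)$ and put $\Delta=\det(F_{il})$. Then $\Delta\cdot(w_l-w_l^0)\in I$ for all $l$, so each $w_l$ acts on $\Delta\psi$ by $w_l^0$.

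The matrix $(F_{il}(0))$ is congruent to the scalar $\varpi^c$ modulo $\varpi^{m-c}$, so $\ord\Delta(0)=cn$. Since $\Delta\psi\equiv\Delta(0)\psi\pmod{\varpi^m}$, the vector $\Delta(0)^{-1}\Delta\psi$ is as required.
\end{proof}

\begin{proposition}\label{lift}
Let $m$ be large. For most $j$ there is an eligible newform $g$ of level $NS_jq_j$ such that $T_g\equiv T\pmod{\varpi^m}$ and $z_g(\mathbf1)\equiv u\cdot\spe z(S)\pmod{\varpi^m}$ for some $u\in\cO^\times$.
\end{proposition}

\begin{proof}
The complex $C^{\mathrm{ad}}(S\boldsymbol q)$ has finitely generated cohomology and finite $H^1$. So there is $c\geq2$ such that $H^1(C^{\mathrm{ad}}(S\boldsymbol q)\otimes\cO/\varpi^{m'})$ has length at most $c$ for all $m'$. Put $m'=m+c^2$. For most $j$ we have $j\geq m'$, and the same bound holds for the adjoint Selmer complex of level $S_jq_j$ modulo $\varpi^{m'}$. Write $q=q_j$.

\emph{Step 1: an eigenform modulo $\varpi^{m'}$.} Specializing $\psi_{j,S}$ at $f$ gives an $\cO/\varpi^{m'}$-form $\psi$ of discriminant $DS_j$. We may take its level $s$ to be at least $m'$. For most $j$ we have $z(\psi)(\mathbf1)\equiv\spe z(S)$.

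Let $\varpi_q=(q,1)\in K_q^\times$ and $\psi'=(1+\varpi_q)\psi$. This is a form of Eichler level $Mq$, non-zero modulo $\varpi$ by Theorem \ref{ihara}. Its two traces to level $M$ vanish, because $(T_q+q+1)\psi=0$. Also $z(\psi')(\mathbf1)=2z(\psi)(\mathbf1)$, because $\varpi_q$ permutes the points $[at^n]$. Let $\tilde\psi'$ be the functional of weight $k$ given by Lemma \ref{control}(3).

Let $\mathcal M$ be the kernel of the two trace maps at $q$ on the $U_p$-ordinary part of $\Hom(\cH(X_\Iw(q),\sL),\cO)$. These maps are jointly surjective, by Theorem \ref{ihara} for $\sL/\varpi$. So their kernel commutes with reduction, and $\tilde\psi'\in\mathcal M/\varpi^{m'}$. It is a primitive eigenvector with the eigenvalues of $f$.

\emph{Step 2: the tangent space.} Let $\fh$ be the reduced local algebra generated by the good Hecke operators on $\mathcal M$, and let $\rho_\fh$ be its Galois representation. The newforms occurring in $\mathcal M$ are ordinary of weight $k>2$, hence of level prime to $p$. They are unramified twists of Steinberg at the primes dividing $DS_jq$.

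At $p$ and at each $\ell\mid S_jq$, the two diagonal characters are residually distinct. So $\rho_\fh$ is triangular over $\fh$ at these places. At $p$, inertia acts on the quotient by $\chi^{-r}$. At $\ell$, the diagonal characters are $\epsilon\chi$ and $\epsilon$, where $\epsilon$ is the unramified character given by the sign of $\ell$. A derivation $\fh\to\cO/\varpi^{m'}$ therefore gives a class in $H^1(\Q,\ad T/\varpi^{m'})$ satisfying the conditions of \S\ref{adjoint}. The class determines the derivation, since traces generate $\fh$. Hence $\Omega_{\fh/\cO}\otimes\cO/\varpi^{m'}$ has length at most $c$.

\emph{Step 3: the lift.} By Lemma \ref{hensel}, $\tilde\psi'$ is congruent modulo $\varpi^m$ to a primitive eigenvector in $\mathcal M$. Let $g$ be its newform. Comparing traces gives $T_g\equiv T\pmod{\varpi^m}$. By Lemma \ref{euler}(1), the level of $g$ is exactly $NS_jq$. So the eigenvector is a multiple of $\phi_g^\sharp$, and a unit multiple by Lemma \ref{control}(1). Thus $z_g$ is congruent modulo $\varpi^m$ to a unit multiple of $z(\psi')$.
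\end{proof}

\subsection{Proof of the main conjectures}

\begin{theorem}\label{main}
In both cases \textup{(I)} and \textup{(II)}, $d_\fP=0$ for every height one prime $\fP$ of $R$.
\end{theorem}

\begin{proof}
With $\mathsf M(S)$ as in \eqref{matrix} and $E$ as in Lemma \ref{euler}, put
\[
\delta=z(S)^2E\big/\det\mathsf M(S).
\]
At a height one prime $\fP$, the module $H^2(C(S))_\fP$ is an extension of $\bigoplus_{v\in\Sigma}H^2(K_v,\bT)_\fP$ by $H^2(\bar C(S)_\fP)$. So $\delta$ has valuation $d_\fP$ at $\fP$. By Proposition \ref{rigid} and the normality of $R$, we have $\delta\in R$. As $R$ is local, it remains to show that $\spe(\delta)$ is a unit.

Put $h=\ord\spe\det\mathsf M(S)$. This is the length of $H^2(C(S)\otimes_{\spe}\cO)$, and it is finite by the choice of $S$. Take $m>h$ large. For most $j$, the group $H^2(C(S_j,T/\varpi^m))$ has length $h$, and there is a newform $g$ as in Proposition \ref{lift}. Consider
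\[
C'_g=\mathrm{Cone}\Bigl(C_g\to\bigoplus_{\ell\mid S_j}H^2(K_\ell,T_g)[-2]\Bigr)[-1].
\]

The local condition of $C_g'$ at $\ell\mid S_j$ is $H^1(K_\ell,T_g)[-1]$. The group $H^1(K_\ell,T_g)$ is finite, so it is a quotient of $H^1(K_\ell,\cO(1))$, where $\cO(1)\subset T_g$ is the line fixed by inertia. After derived reduction modulo $\varpi^m$, this condition maps isomorphically onto the local $H^0$, and injectively into the local $H^1$ with image $H^1_{\mathrm{ord}}$. The places above $q_j$ contribute nothing, by \eqref{invisible}. Hence
\[
C'_g\otimes^L\cO/\varpi^m\simeq C(S_j,T/\varpi^m).
\]
As $m>h$, it follows that $H^3(C_g')=0$ and that $H^2(C'_g)$ has length $h$. The factors $e_v(g)$ are units for $v\mid S_jq_j$, so \eqref{tam} gives
\[
\len H^2(C_g)=h+\sum_{\ell\mid S_j}\ord c_\ell(g).
\]

Theorem \ref{rankzero} applies with $d=DS_j$, because $S_j$ has more prime factors than $D$. Comparing the two formulas, the terms at $S_j$ cancel:
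\[
h=2\ord z_g(\mathbf1)+\sum_{q\mid D}\ord c_q(g)+\sum_{v\in\Sigma}\ord e_v(g).
\]
In particular $\ord z_g(\mathbf1)<m$, so $\ord z_g(\mathbf1)=\ord\spe z(S)$. For large $m$, the congruence $T_g\equiv T$ and Lemma \ref{euler} show that the two sums add up to $\ord\spe(E)$. Therefore $\ord\spe(\delta)=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}, \ref{B} and \ref{C}]
The element $z$ is non-torsion, by Corollary \ref{nonzero} and \eqref{matrix}. The ranks are given by Lemma \ref{rank} for the empty chain, together with Lemma \ref{duality}(3). By the same lemma, the equalities $d_\fP(\emptyset)=0$ of Theorem \ref{main} say that
\[
\cchar_R\bigl(\mathcal X(\T)_\tors\bigr)=\cchar_R\bigl(\mathcal S(\T)/Rz\bigr)^2
\]
in the indefinite setting, and that $\cchar_\Lambda\mathcal X(T)=(z^2)$ in the definite one. In the latter case complex conjugation gives $\mathcal X(T)\simeq\mathcal X(T)^\iota$. So $(z)=(z^\iota)$, and $(z^2)=(\theta_\infty\theta_\infty^\iota)$. Finally, in case (I), Corollary \ref{nonzero} shows that $i_{(\varpi)}(\emptyset)=0$. Hence the $\mu$-invariants vanish.
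\end{proof}

\end{document}
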